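\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Sp{\mathbb{S}^2}\def\HHH{\mathbb{H}^2}
\def\pr{\partial}\def\eps{\epsilon}
\def\BB{\mathcal{B}}\def\DD{\mathcal{D}}\def\EE{\mathcal{E}}\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}\def\NN{\mathcal{N}}\def\PP{\mathcal{P}}\def\QQ{\mathcal{Q}}
\def\SS{\mathcal{S}}\def\XX{\mathcal{X}}\def\YY{\mathcal{Y}}\def\ZZ{\mathcal{Z}}
\def\sB{\mathsf{B}}\def\sD{\mathsf{D}}\def\sH{\mathsf{H}}\def\sI{\mathsf{I}}
\def\sM{\mathsf{M}}\def\sn{\mathsf{n}}\def\sr{\mathsf{r}}
\def\f{\mathbf{f}}\def\g{\mathbf{g}}\def\bv{\mathbf{v}}\def\e{\mathbf{e}}
\def\Phiring{\mathring{\Phi}}
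\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\title[Singularities for the wave-map equation in Kerr spaces]{On the formation of singularities for the axially symmetric wave-map equation in Kerr spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ernst potential of a Kerr spacetime is a stationary wave map into the hyperbolic plane. Ionescu and Klainerman proposed its stability as a model for the axially symmetric stability of Kerr. We show that the large data form of their conjecture is false, for all $|a|\le M$. There are smooth, compactly supported, admissible perturbations of arbitrarily small energy which blow up in finite time, at any prescribed point of the axis outside the black hole. The singularities are modeled on an infinite family of smooth, non-radial, self-similar solutions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
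\tableofcontents

\section{Introduction}

The stability of the subextremal Kerr family under small perturbations has recently been proved by Hintz \cite{Hi} and by Szeftel \cite{Sz}. The fate of large perturbations, which is the subject of the weak cosmic censorship and final state conjectures, remains open. Axial symmetry is a natural setting for this question, since the vacuum equations then reduce to a wave map with negatively curved target, coupled to a $2+1$ metric \cite{We}. In this paper we answer it for the model obtained by freezing the metric.

\subsection{The model problem}
Let $\mathcal K(M,a)$, $|a|\le M$, be a Kerr exterior, with Boyer--Lindquist coordinates $(t,\sr,\vartheta,\varphi)$. Ionescu and Klainerman \cite{IK} consider axially symmetric wave maps $\Phi=(X,Y)$ from $\mathcal K(M,a)$ to the half-plane $\HHH=\{X>0\}$,
\begin{equation}\label{WM}
X\square X=\mathbf D^\mu X\mathbf D_\mu X-\mathbf D^\mu Y\mathbf D_\mu Y,\qquad
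X\square Y=2\mathbf D^\mu X\mathbf D_\mu Y .
\end{equation}
The Ernst potential $\Phiring=(A,B)$, formed by the squared length and the twist potential of $\pr_\varphi$, is a stationary solution. The function $A$ vanishes on the axis. We call $\Phi$ \emph{admissible} if $\log(X/A)$ and $(Y-B)/A^2$ are smooth and axially symmetric. For smooth perturbations this is the condition of \cite{IK}.

Let $\Delta_{\mathcal K}=\sr^2-2M\sr+a^2$. We use the Weyl coordinates $x=(x_1,x_2,z)$,
\[
w=x_1+ix_2=\sqrt{\Delta_{\mathcal K}}\,\sin\vartheta\, e^{i\varphi},\qquad z=(\sr-M)\cos\vartheta,\qquad \rho=|w|,
\]
which are smooth outside the horizon. Let $\nabla,\Delta$ be the Euclidean operators in $x$. On axially symmetric functions, the wave operator and the inverse metric of $\mathcal K(M,a)$ are the same positive multiple of
\begin{equation}\label{weyl}
-\sn^2\pr_t^2+\Delta\quad\text{and}\quad -\sn^2f_tg_t+\nabla f\cdot\nabla g,
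\end{equation}
where
\[
\sn^2=\frac{(\sr^2+a^2)^2-a^2\Delta_{\mathcal K}\sin^2\vartheta}{\Delta_{\mathcal K}\,[(\sr-M)^2\sin^2\vartheta+\Delta_{\mathcal K}\cos^2\vartheta]}.
\]
Admissible solutions have a conserved energy, with the nonnegative density
\[
\e[\Phi]=\sn^2\Big(\frac{X_t^2+Y_t^2}{X^2}\Big)+\Big|\nabla\log\frac{X}{\rho^2}\Big|^2+\frac{|\nabla Y|^2}{X^2}.
\]

The Partial Stability Conjecture of \cite{IK} asserts that $\Phiring$ is asymptotically stable. Its context is perturbative, but in \cite[Section 1.3]{IK} it is restated with no smallness hypothesis. This suggests the following question.

\medskip
\noindent{\bf Large Data Problem.} {\it Do all admissible initial data which agree with those of $\Phiring$ outside a compact set lead to global smooth solutions converging to $\Phiring$? Is this true at least for perturbations of small energy?}
\medskip

Several facts point towards a positive answer.
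\begin{enumerate}
\item The linearized system has a coercive energy for all $|a|\le M$, and its solutions decay if $|a|\ll M$ \cite{IK}. In the latter range Stogin \cite{St} proved nonlinear stability for data which are small in high order norms.
\item The static part of the energy is convex along geodesic deformations \cite{SZ}, and the stationary problem has a unique solution \cite{We}.
\item Away from the axis, \eqref{WM} is a wave map equation in $2+1$ dimensions. Wave maps from $\R^{2+1}$ to $\HHH$ are globally regular for data of any size \cite{KS,ST}.
\item If $a=0$ and $Y=0$, then $\log(X/A)$ solves the linear wave equation.
\end{enumerate}

\subsection{Statement of the results}
We show that the answer to both questions is negative.

\begin{theorem}\label{Main}
Assume that $M>0$, $|a|\le M$, and that $\Phi$ is an admissible solution of \eqref{WM} for $0\le t\le1$, for example $\Phi=\Phiring$. Let $o$ be a point of the axis outside the horizon and let $\varepsilon\in(0,1)$. Then there are a ball $\mathcal O$ centered at $o$ of radius at most $\varepsilon$, a time $t_*\in(0,\varepsilon)$, and an admissible solution $\Phi'=(X',Y')$, defined for $0\le t\le t_*$ except at the point $(t_*,o)$, with the following properties:
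\begin{enumerate}
\item[(a)] $\Phi'=\Phi$ outside $\mathcal O$, and $\int_{\mathcal O}\big(\e[\Phi']+\e[\Phi]\big)\,dx\le\varepsilon$ at $t=0$;
\item[(b)] for some $C>0$ and $|\kappa|\le\varepsilon$,
\[
\lim_{t\uparrow t_*}\,(t_*-t)^{3+\kappa}\,\frac{X'}{A}(t,o)=C .
\]
\end{enumerate}
\end{theorem}

In particular, the hyperbolic distance between $\Phi'$ and $\Phiring$ becomes unbounded at a point visible from infinity. Data leading to such a singularity are dense in the energy topology.

The singularity is best described in other variables. Near $o$ we have $B=B_0+\rho^4\cdot(\text{smooth})$, with $B_0$ constant. We apply an isometry of $\HHH$ and define $(u,y)$ by
\begin{equation}\label{inv}
\frac1{X+i(Y-B_0)}=\frac1p-iy,\qquad p=\rho^2e^u .
\end{equation}
Then $X=p/(1+p^2y^2)$ and $Y-B_0=p^2y/(1+p^2y^2)$. Hence $\Phi$ is admissible near $o$ if and only if $u$ and $y$ are smooth and axially symmetric. The target metric is $p^{-2}dp^2+p^2dy^2$, so \eqref{WM} becomes
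\begin{equation}\label{sys}
\square u=\rho^4e^{2u}\,\pr y\cdot\pr y,\qquad \square y+\frac4\rho\,y_\rho+2\,\pr u\cdot\pr y=0 ,
\end{equation}
where $\square$ and the dot now denote the expressions in \eqref{weyl}. We move $o$ to the origin, set $r=|x|$, and use the time $T=(t_*-t)/\sn(o)$, so that $\sn(0)=1$. The \emph{flat system} is \eqref{sys} with $\sn\equiv1$. It has the explicit solution
\begin{equation}\label{cone}
u_*=\log\frac{3}{r(\rho^2+4z^2)},\qquad y=T,
\end{equation}
which is singular on the line $x=0$.

\begin{theorem}\label{SelfSim}
There are numbers $\kappa_j\to0$ and axially symmetric solutions $(u_j,y_j)$ of the flat system, smooth on $\{T\ge0\}\setminus\{(0,0)\}$, such that for all $\lambda>0$
\begin{equation}\label{homog}
u_j(\lambda T,\lambda x)=u_j(T,x)-(3+\kappa_j)\log\lambda,\qquad y_j(\lambda T,\lambda x)=\lambda^{1+\kappa_j}y_j(T,x).
\end{equation}
They converge to \eqref{cone} locally uniformly on $\{x\ne0\}$.
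\end{theorem}

\begin{remark}
Self-similar blow-up of supercritical wave maps was discovered by Shatah \cite{Sh}, for the target $\mathbb S^3$. Negatively curved targets admitting blow-up were constructed in space dimensions $7$ \cite{CST}, $8$ and higher \cite{DG}, and $6$ \cite{Wei}. These solutions are equivariant and solve ordinary differential equations. Self-similarity up to an isometry of $\HHH$, as in \eqref{homog}, appears in numerical work on spherical axion-dilaton collapse \cite{EHH,AH}. The idea of matching a concentrated steady state to a singular one through an oscillating tail is known for radial problems, see \cite{Bi,CRS}.
\end{remark}

\subsection{Main difficulties}
\begin{enumerate}
\item {\it The axis.} An admissible map sends the axis to the ideal boundary of $\HHH$. This rules out spherical symmetry, and the profiles solve a partial differential system which changes type on the light cone.
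\item {\it The steady state.} We need a smooth static solution asymptotic to $u_*$. It is not explicit, and we do not know that it is unique or nondegenerate. We must nevertheless show that the leading term of its tail does not vanish.
\item {\it The light cone.} Smoothness across the light cone imposes solvability conditions. The linearization at \eqref{cone} is a coupled system whose angular operators do not commute, and we have to count these conditions without separating variables.
\end{enumerate}

\subsection{Conclusions}
Positivity of the energy and negative curvature of the target do not prevent naked singularities in the model of \cite{IK}. A large data theory for the axially symmetric vacuum equations will have to use the response of the metric. Theorem \ref{Main} makes no assertion about those equations. It is also consistent with stability for small data in high order norms, since our perturbations are large in $L^\infty$. We do not address the stability of the blow-up.

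\subsection{Organization}
Section \ref{S2} contains the equations and the function spaces, and section \ref{S3} an outline of the construction. The static problem is solved in section \ref{S4} and the linearized problem in section \ref{S5}. Theorems \ref{SelfSim} and \ref{Main} are proved in sections \ref{S6} and \ref{S7}. The appendix collects the tools we use: facts (E1), (E2) on conical elliptic operators, the degree modulo two, and a lemma on homogeneous wave equations.

\section{Derivation of the main equations}\label{S2}

\subsection{Removing the degeneracy on the axis}
Let $\beta=w^2y$. For axially symmetric $f$ and $y$,
\begin{equation}\label{beta}
w^2\Big(\Delta+\frac4\rho\pr_\rho\Big)y=\Delta\beta,\qquad
w^2f_\rho y_\rho=4\,\pr_wf\,\pr_{\bar w}\beta,\qquad
\rho^4y_\rho^2=4|\pr_{\bar w}\beta|^2 .
\end{equation}
Therefore \eqref{sys} is equivalent to
\begin{equation}\label{sysbeta}
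\begin{split}
\square u&=e^{2u}\big(-\sn^2|\beta_T|^2+|\beta_z|^2+4|\pr_{\bar w}\beta|^2\big),\\
\square\beta&=-2\big(-\sn^2u_T\beta_T+u_z\beta_z+4\,\pr_wu\,\pr_{\bar w}\beta\big).
\end{split}
\end{equation}
This is a semilinear wave system with smooth coefficients in $3+1$ dimensions. It is equivariant under rotations and reflections of the $w$-plane, and its smooth invariant solutions are exactly the pairs $(u,w^2y)$ with $u,y$ real, smooth and axially symmetric. Whenever we apply elliptic or hyperbolic theory to a function of the type of $y$, it is applied to $w^2y$. Products are estimated by means of \eqref{beta}.

\subsection{The self-similar system}
Until section \ref{S7} we take $\sn\equiv1$, and \emph{all functions are axially symmetric and even in $z$}. We write
\begin{equation}\label{ansatz}
u=\tilde u-\kappa\log T,\qquad y=\frac{T^{1+\kappa}}{1+\kappa}+T^\kappa\tilde y,
\end{equation}
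where $\tilde u+3\log T$ and $\tilde y$ are homogeneous in $(T,x)$ of degrees $0$ and $1$. Such functions are identified with their restrictions to $T=1$. There, $\pr_T$ acts as $d-x\cdot\nabla$ on functions of degree $d$. Let
\[
\tilde p=\rho^2e^{\tilde u},\qquad \sD=(\sD_T,\nabla),\qquad \sD_T=\pr_T+\kappa,\qquad
\sB_u=\Delta+\frac4\rho\pr_\rho+2\nabla u\cdot\nabla .
\]
Note that $\sB_uf=p^{-2}\nabla\cdot(p^2\nabla f)$. The flat system becomes $N_1=N_2=0$, with
\begin{equation}\label{N}
\begin{split}
N_1&=\square\tilde u-\kappa+\tilde p^2\big(1+2\sD_T\tilde y-\sD\tilde y\cdot\sD\tilde y\big),\\
N_2&=\sB_{\tilde u}\tilde y-\tilde y_{TT}-2\tilde u_T(1+\sD_T\tilde y)+\kappa+\kappa(\kappa+1)\tilde y .
\end{split}
\end{equation}
Let $p_*=\rho^2e^{u_*}$, $L_*=\Delta+2p_*^2$ and $\sB_*=\sB_{u_*}$. The linearization of the flat system at \eqref{cone} is
\begin{equation}\label{lin}
\LL(\phi,\psi)=\big(L_*\phi-\phi_{TT}+2p_*^2\psi_T,\ \ \sB_*\psi-\psi_{TT}-2\phi_T\big).
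\end{equation}
We denote by $\PP$ its action, at $T=1$, on pairs $\Psi=(\phi,\psi)$ of degrees $(0,1)$. The linearization of \eqref{N} at $(\tilde u,\tilde y,\kappa)=(u_*,0,0)$ is
\[
\widetilde\PP(\Psi,\kappa)=\PP\Psi+\kappa(-1,1).
\]

\subsection{Function spaces}
Let $\BB=\{r<2\}$. On $\R^3\setminus\{0\}$ and on $\BB\setminus\{0\}$ we set
\[
\|f\|_{H^j_\sigma}^2=\sum_{|\alpha|\le j}\int r^{2|\alpha|-2\sigma-3}|\nabla^\alpha f|^2\,dx,\qquad
\|f\|_{\HH^j_\sigma}=\|w^2f\|_{H^j_{\sigma+2}} .
\]
On $\R^3$ we replace $r$ by $1+r$. In all cases $\sigma$ corresponds to the size $r^\sigma$. We fix a smooth function $\chi(r)$, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. We also fix an integer $k\ge10$, large enough for the applications of Lemma \ref{wave} in sections \ref{S5} and \ref{S6}. It depends only on the solution \eqref{cone} in the region $1/4\le r\le2$.

\section{Main ideas in the proof of Theorem \ref{SelfSim}}\label{S3}

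A pair $(U(x),T)$ solves the flat system if and only if
\begin{equation}\label{gelf}
F(U):=\Delta U+\rho^4e^{2U}=0 .
\end{equation}
Thus the timelike gradient of $y$ produces a focusing equation of Gelfand type, despite the sign of the curvature. The solution \eqref{cone} is self-similar and smooth across the light cone. We remove its singularity by inserting a smooth solution $U$ of \eqref{gelf}, rescaled to the size $\eps T$.

At infinity $U-u_*$ behaves like $\Re(cr^{-1/2+i\gamma})$ times an angular function, with $c\in\C$ and $\gamma>0$. After rescaling, this tail perturbs \eqref{cone} by an amount $\eps^{1/2}$, with a phase that rotates as $\eps\to0$. In section \ref{S5} we show that, once $\kappa$ is adjusted, at most one real linear condition on the tail is needed for smoothness across the light cone. The reason is that elements of the cokernel are supported in a cone, which gives a sign to a Wronskian of their Fourier transforms in time. If $c\neq0$, the rotation of the phase lets us meet this condition infinitely often.

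In section \ref{S4} we obtain $U$ by deforming the weight $\rho^4$ to $1$ and counting solutions modulo two. A Green identity for the scaling symmetry shows that the solutions with $c=0$ contribute nothing to the count. The remaining solutions therefore have odd degree, and this replaces nondegeneracy in the gluing argument.

\section{The static problem}\label{S4}

\subsection{Homogeneous solutions}
For $m\in[0,2]$ let $n=m+1$ and
\[
F_m(U)=\Delta U+p^2,\qquad p=\rho^me^U ,
\]
so that $F=F_2$. The equation $F_m(U)=0$ is invariant under $U\mapsto U(\lambda\,\cdot)+n\log\lambda$. Let $\omega=x/r$ and $\sinh\zeta=z/\rho$. On functions of $\zeta$ we have $\Delta=\rho^{-2}\pr_\zeta^2$. If $W(\omega)-n\log r$ is a solution with $W$ bounded, then $q=\log(\rho p)$ is an even solution of $q_{\zeta\zeta}=-e^{2q}$ with $q=-n|\zeta|+O(1)$. Hence $e^q=n/\cosh n\zeta$, and the only such solution is
\begin{equation}\label{um}
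u_m=\log\frac{2n}{(r+z)^n+(r-z)^n}=:W_m(\omega)-n\log r .
\end{equation}
In particular $u_2=u_*$. We write $\rho^me^{u_m}=P_m(\omega)/r$ and $L_m=\Delta+2r^{-2}P_m^2$.

The mean of $P_m^2$ over $\Sp$ is $n$, so the top eigenvalue $\lambda_0$ of $\Delta_{\Sp}+2P_m^2$ is at least $2$. The odd function $\tanh n\zeta$ is an eigenfunction with eigenvalue $0$ and exactly one zero. By Sturm's theorem it is the second axially symmetric eigenfunction. On even functions, all eigenvalues other than $\lambda_0$ are therefore negative. It follows that
\begin{equation}\label{roots}
\text{the only indicial roots of $L_m$ with real part in $[-1,0]$ are }-\tfrac12\pm i\sqrt{\lambda_0-\tfrac14}.
\end{equation}

For $m=2$ we denote these roots by $\nu=-\frac12+i\gamma$ and $\bar\nu$, with $\gamma>0$. Let $\Theta(\omega)$ be the top eigenfunction, normalized in $L^2(\Sp)$, and let $e_c=\Re(cr^\nu)\Theta$ for $c\in\C$. Then $L_*e_c=0$ and
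\begin{equation}\label{wronsk}
\int_{|x|=r}\big(e_c\,\pr_re_{c'}-e_{c'}\,\pr_re_c\big)\,dS=\gamma\Im(c\,\overline{c'}).
\end{equation}
Consider the affine Hilbert space
\[
\XX=\big\{U=\chi(u_*+e_c)+V:\ c=c(U)\in\C,\ V\in H^{k+1}_{-3/4}(\R^3)\big\}.
\]
The map $F:\XX\to H^{k-1}_{-11/4}$ is real analytic. The main result of this section is the following.

\begin{proposition}\label{core}
Let $\ell:\C\to\R$ be a nonzero real linear map. Then $U\mapsto\big(F(U),\ell(c(U))\big)$ is a Fredholm map of index zero on $\XX$. Its zero set contains a compact, relatively open subset $\ZZ$ of degree $1$ modulo two.
\end{proposition}

\subsection{A priori estimates}
Let $\SS_m$ be the set of $U\in\chi u_m+H^2_{-1/4}(\R^3)$ with $F_m(U)=0$ and $U(0)=0$. By elliptic regularity these functions are $C^2$, and $|U-u_m|+r|\nabla(U-u_m)|=O(r^{-1/4})$ at infinity.

\begin{lemma}\label{planes}
If $U\in\SS_m$ then $U_z<0$ for $z>0$. If $m=0$ then $U$ is radial.
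\end{lemma}

\begin{proof}
We use moving planes \cite{GNN}. Let $\mathbf u$ be the unit vector along the $z$-axis, or any unit vector if $m=0$. The first Dirichlet eigenvalue of $-\Delta_{\Sp}-2P_m^2$ on the hemisphere $\{\omega\cdot\mathbf u>0\}$ is $0$. On a slightly larger cap it is at least $-1/16$; let $\Theta_1>0$ be the eigenfunction there. Then $h=r^{-1/8}\Theta_1$ satisfies $(\Delta+2p^2)h<0$ on $\{x\cdot\mathbf u\ge0,\ r\ge R_0\}$, for some $R_0$.

For $\lambda\ge0$ let $x^\lambda$ be the reflection of $x$ in the plane $x\cdot\mathbf u=\lambda$, and let $D_\lambda(x)=U(x)-U(x^\lambda)$ on $\{x\cdot\mathbf u\ge\lambda\}$. Convexity of the exponential gives $(\Delta+2p^2)D_\lambda\ge0$. Since $u_m(x)\le u_m(x^\lambda)$, we have $\limsup D_\lambda/h\le0$ at infinity. By the maximum principle, $D_\lambda\le0$ holds everywhere as soon as it holds for $r\le R_0$. In particular it holds for $\lambda\ge R_0$.

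If $\lambda>0$ then $D_\lambda\not\equiv0$. Otherwise the symmetry $U(-x)=U(x)$ would make $U$ periodic, whereas $U\to-\infty$. The strong maximum principle and Hopf's lemma now show that the set of $\lambda>0$ with $D_\lambda\le0$ is open, and that $\mathbf u\cdot\nabla U<0$ on the corresponding planes. This set is also closed in $(0,\infty)$, so it is all of $(0,\infty)$. If $m=0$, the inequality $D_0\le0$ for all $\mathbf u$ shows that $U$ is radial.
\end{proof}

Let $s=\log r$ and $W=U+ns$, and let $\langle\cdot\rangle$ be the mean over $\Sp$. On the cylinder $\R\times\Sp$ the equation reads
\begin{equation}\label{cyl}
W_{ss}+W_s+\Delta_{\Sp}W-n+r^2p^2=0,\qquad r^2p^2=(\rho/r)^{2m}e^{2W}.
\end{equation}
We define
\[
\sM(s)=\frac1{4\pi r}\int_{|x|<r}p^2\,dx=-\langle U_s\rangle,\qquad \sI(s)=\frac1{4\pi r}\int_{|x|<r}|\nabla U|^2\,dx .
\]
Multiplying the equation by $x\cdot\nabla U$ and integrating over $\{|x|<r\}$, we get
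\begin{equation}\label{poh1}
\sI=(2n+1)\sM+\big\langle r^2|\nabla U|^2-2U_s^2-r^2p^2\big\rangle .
\end{equation}
Since $\sI'+\sI=\langle r^2|\nabla U|^2\rangle$ and $\sM'+\sM=\langle r^2p^2\rangle$, this can be rewritten as
\begin{equation}\label{poh2}
(\sI-\sM)'=2\langle U_s^2\rangle-2n\sM .
\end{equation}
In the next two lemmas the constants are independent of $m$ and of $U\in\SS_m$.

\begin{lemma}\label{local}
If $\int_{s_0-3}^{s_0+3}\langle U_s^2\rangle\,ds\le K$, then $W\le C_K$ and $\|\nabla_{s,\omega}W\|_{C^{1/2}}\le C_K$ for $|s-s_0|\le1/2$.
\end{lemma}

\begin{proof}
We do not use the condition $U(0)=0$, so we may assume by scaling that $s_0=0$. Since $e^s\sM$ is increasing, $p^2$ is bounded in $L^1$ of the shell $\Omega=\{|s|<2\}$. Let $\bar U$ be the mean of $U$ on $\Omega$. Jensen's inequality gives $\bar U\le C$. If we integrate \eqref{cyl} against a bump function of $s$, we find that the spherical Laplacian of the averaged function is bounded in $L^1(\Sp)$. Together with the bound on $U_s$, this shows that $U-\bar U$ is bounded in $L^1(\Omega)$, hence in $W^{1,4/3}_{\rm loc}(\Omega)$. It now suffices to bound $p^2$ in $L^2(\{|s|\le1\})$. Indeed, $U-\bar U$ is then bounded in $H^2\subset L^\infty$ on a smaller shell, so $p$ is bounded there and the $C^{1,1/2}$ estimate follows.

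Consider first the region $z>0$. There $-U_z$ is a positive solution of the linearized equation, so $2\int p^2f^2\le\int|\nabla f|^2$ for $f$ supported in it. As in \cite{CR} we take $f=p\eta$, with $\eta$ a cutoff function. The identity $\Delta(p^2)=4|\nabla p|^2-2p^4$, which holds across the axis in the sense of distributions, gives
\[
\frac32\int p^4\eta^2\le C\int p^2\big(|\nabla\eta|^2+|\Delta(\eta^2)|\big)\le C_{K,\eta}.
\]

It remains to consider a neighborhood of a point $x_0$ of the equatorial plane. It is enough to show that every sequence of solutions has a subsequence for which $p^2$ is bounded in $L^2$ near $x_0$. We work in the $(\rho,z)$-plane, where
\[
-(U_{\rho\rho}+U_{zz})=p^2+U_\rho/\rho ,
\]
and the last term is bounded in $L^{4/3}$. Along a subsequence, $p^2$ converges weakly to a measure $\mu$, and $U-\bar U$ converges to a function $V$ with $\pr_rV\in L^2$. By the representation formula,
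\[
\lambda\nabla V(x_0+\lambda\xi)\to-\frac{\mu(\{x_0\})}{2\pi}\,\frac{\xi}{|\xi|^2}\quad\text{in }L^1_{\rm loc}(\R^2)\text{ as }\lambda\to0 .
\]
On the other hand $\lambda\,\pr_rV(x_0+\lambda\xi)\to0$ in $L^2_{\rm loc}$. Hence $\mu(\{x_0\})=0$, and on a small disc about $x_0$ the right-hand side of the equation eventually has $L^1$ norm at most $\pi/2$. The inequality of Brezis--Merle \cite[Theorem 1]{BM} states that if $-\Delta v=f$ in a disc and $v=0$ on its boundary, then $\int\exp(2\pi|v|/\|f\|_{L^1})\le C$. The harmonic part of $U-\bar U$ is controlled by its $L^1$ norm. Therefore $e^{4(U-\bar U)}$ is bounded in $L^1$ of a smaller disc, as desired.
\end{proof}

\begin{lemma}\label{compact}
The set $\{(m,U-\chi u_m):m\in[0,2],\ U\in\SS_m\}$ is compact in $[0,2]\times H^2_{-1/4}$.
\end{lemma}

\begin{proof}
{\it Step 1: bounds at all scales.} Let $G(s)=\int_{s-3}^{s+3}(\sI-\sM)$. Its limits at $\pm\infty$ are uniformly bounded. If $\sup G$ exceeds both limits, it is attained at some $s_0$. On $I=[s_0-3,s_0+3]$ the identity \eqref{poh2} then gives
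\[
\int_I\langle U_s^2\rangle=n\int_I\sM\le n\Big(6\int_I\langle U_s^2\rangle\Big)^{1/2},
\]
so $\int_I\langle U_s^2\rangle\le54$. Lemma \ref{local} and \eqref{poh1} bound $\sI(s_0)$, and \eqref{poh2} bounds $G(s_0)$. Thus $G\le C$ in all cases.

Since $e^s\sI$ is increasing and $\int_{s-3}^{s+3}\sM\le C\,\sI(s+3)^{1/2}$, we obtain $\sup\sI\le C+C(\sup\sI)^{1/2}$. The supremum is finite, hence uniformly bounded. Lemma \ref{local} now applies at every scale, and
\begin{equation}\label{global}
W\le C,\qquad\|\nabla_{s,\omega}W\|_{C^{1/2}}\le C\qquad\text{on }\R\times\Sp .
\end{equation}

{\it Step 2: uniform convergence at infinity.} Let
\[
\sH(s)=\big\langle\tfrac12W_s^2-\tfrac12|\nabla_\omega W|^2+\tfrac12r^2p^2-nW\big\rangle-\sH_m ,
\]
where the constant $\sH_m$ makes $\sH$ vanish on $W_m$. By \eqref{cyl}, $\sH'=-\langle W_s^2\rangle$. By \eqref{global}, $\sH=-nW+O(1)$. Thus $\sH$ decreases from $+\infty$ to $0$.

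Consider a sequence of solutions and of unit intervals on which $\sH$ is bounded and has oscillation tending to zero. After translation, a subsequence converges in $C^1$ to a bounded solution of \eqref{cyl} which is independent of $s$. By \eqref{um} this limit is $W_m$, and $\sH\to0$. We draw two conclusions. For $0<\theta<K$, the interval $\{\theta\le\sH\le K\}$ has length at most $C_{\theta,K}$. On $\{\sH\le\theta\}$, the function $W-W_m$ is uniformly small if $\theta$ is small.

Fix $K$ large and let $\sH(s_K)=K$. For $s\le s_K$ we have $r^2p^2\le1/2$, so $\sM\le1/2$ and $\langle W\rangle'=n-\sM\ge1/2$. It follows that $r^2p^2+\sM\le Ce^{s-s_K}$ there. Since $U(0)=0$, we have $\langle U\rangle=-\int_{-\infty}^s\sM$, and so $|U|\le C$ for $s\le s_K$. As $W(s_K,\cdot)=O(1)$, this gives $|s_K|\le C$. Consequently the functions $U$ are uniformly bounded on compact sets, and $U-u_m\to0$ at infinity uniformly in $m$ and $U$.

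{\it Step 3: the rate.} The function $v=U-u_m$ satisfies $(L_m+q)v=0$ with $|q|\le Cr^{-2}|v|$. By Step 2 there is a uniform $R_1$ such that $r^2q$ is small for $r\ge R_1$. By \eqref{roots} and (E1), $L_m$ has the same inverse on $\R^3\setminus\{0\}$ for the weights $-1/4$ and $-1/3$, bounded uniformly in $m$. A Neumann series gives the same statement for $L_m+q\mathbf 1_{r\ge R_1}$. This operator maps $\chi(r/R_1)v$ to a uniformly bounded function supported in a fixed shell. Hence $\chi(r/R_1)v$ is bounded in $H^2_{-1/3}$. Together with local elliptic estimates, this proves compactness.
\end{proof}

\subsection{The degree}
\begin{lemma}\label{degree}
The map $U\mapsto(F(U),U(0))$ is Fredholm of index zero on $\XX$. Its zero set is $\SS_2$, which is compact in $\XX$ and has degree $1$.
\end{lemma}

\begin{proof}
The operator $\Delta+2p^2$ is symmetric, so its indices for the dual weights $-1/4$ and $-3/4$ are opposite. By \eqref{roots} and (E1) they differ by $2$, so they are $1$ and $-1$. Hence $F$ has index $1$ on $\XX$, and
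\[
G_m:H^2_{-1/4}\to H^0_{-9/4}\times\R,\qquad G_m(V)=\big(F_m(\chi u_m+V),V(0)\big),
\]
has index zero. The map $G_m(V)$ is smooth in $(m,V)$, because $H^2\subset L^\infty$ and powers of $\log\rho$ are locally square integrable. By Lemma \ref{compact}, the degree of its zero set does not depend on $m$.

Let $m=0$. By Lemma \ref{planes} the only candidate is the radial solution with $U(0)=0$. It is classical that this solution satisfies $U+\log r=O(r^{-1/2})$ \cite{JL}, so it belongs to $\SS_0$. Let $V$ be in the kernel of $DG_0$. Its radial part vanishes, since $V(0)=0$. Suppose that it has a nonzero component $V_l(r)$ of degree $l\ge2$, say positive near $0$. The function $\Upsilon=-U'>0$ solves the radial equation of degree $1$, so
\[
\big(r^2\Upsilon^2(V_l/\Upsilon)'\big)'=\big(l(l+1)-2\big)V_l\Upsilon .
\]
Thus $r^2\Upsilon^2(V_l/\Upsilon)'$ is positive and increasing. Since $r\Upsilon\to1$, the function $V_l$ does not tend to zero at infinity, a contradiction. The degree is therefore $1$.

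Let $m=2$, and suppose that $G_2(V)\in H^{k-1}_{-11/4}\times\R$. The quadratic terms lie in $H^0_{-5/2}$, so (E2) gives $V\in H^2_{-2/5}$. They then lie in $H^0_{-14/5}$, so (E2) and elliptic regularity give $\chi u_*+V\in\XX$, with continuous dependence on $V$ and $G_2(V)$. The same argument applies to the kernel of $DG_2$. Thus $\SS_2$ is compact in $\XX$, and a small regular value of the map on $\XX$ is a regular value of $G_2$ with the same preimages. The two degrees agree.
\end{proof}

\subsection{The coefficient of the tail}
The rescaling $U_\lambda=U(\lambda\,\cdot)+3\log\lambda$ acts continuously on $\XX$, and $c(U_\lambda)=\lambda^\nu c(U)$. We call the sets $\{\lambda^\nu c_0:\lambda>0\}$, $c_0\ne0$, \emph{spirals}. They are the level sets of $\mathfrak s(c)=\arg c+2\gamma\log|c|\in\R/2\pi\mathbb Z$.

\begin{lemma}\label{tail}
The set $\SS^0=\{U\in\SS_2:c(U)=0\}$ is open and closed in $\SS_2$, and has degree $0$. On $\SS_2\setminus\SS^0$ the function $\mathfrak s(c(U))$ is locally constant.
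\end{lemma}

\begin{proof}
Let $Z=x\cdot\nabla U+3$. Since $Z(0)=3$ and $\SS_2$ is compact, there is a radial $g\in C_c^\infty$ such that $\int gZ>0$ for all $U\in\SS_2$. We consider the solutions $(U,\mu)\in\XX\times\R$ of
\begin{equation}\label{pert}
F(U)=\mu g,\qquad U(0)=0 .
\end{equation}
By Lyapunov--Schmidt reduction they form, locally, a finite-dimensional real analytic set. We use the curve selection lemma \cite{Lo}: a point in the closure of a semianalytic set is the initial point of an analytic arc which otherwise lies in that set.

Let $(U(\tau),\mu(\tau))$ be an analytic arc of solutions with $\mu(0)=0$. With $L=\Delta+2p^2$ we have
\[
L\dot U=\dot\mu g,\qquad LZ=\mu\,(x\cdot\nabla+2)g .
\]
At infinity, $\dot U=e_{\dot c}+O(r^{-3/4})$ and $Z=e_{\nu c}+O(r^{-3/4})$. Green's formula and \eqref{wronsk} give
\begin{equation}\label{green}
\dot\mu\int gZ-\mu\int\dot U\,(x\cdot\nabla+2)g=\gamma\Im\big(\nu c\,\bar{\dot c}\big).
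\end{equation}
If $\mu\not\equiv0$, the left-hand side has the sign of $\mu$ for small $\tau>0$. If $c(0)=0$ and $c=c_j\tau^j+\dots$ with $c_j\ne0$, the right-hand side is $j\gamma^2|c_j|^2\tau^{2j-1}+\dots$, which is positive.

It follows that no point of $\SS^0$ is a limit of solutions of \eqref{pert} with $\mu=0$ and $c\ne0$. Hence $\SS^0$ is open in $\SS_2$, and it is clearly closed. It also follows that no point of $\SS^0$ is a limit of solutions with $\mu<0$. Hence $(\mu g,0)$ has no preimage near $\SS^0$ for small $\mu<0$, and the degree of $\SS^0$ is $0$.

Finally, if $\mu\equiv0$ and $c(0)\ne0$, then \eqref{green} reads $\frac\gamma2|c|^2\frac d{d\tau}\mathfrak s(c)=0$. The curve selection lemma gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
By Lemmas \ref{degree} and \ref{tail} and additivity, there is an open and closed set $\SS'\subset\SS_2$ of degree $1$ on which $c$ takes values in a single spiral. Choose $c_1$ on this spiral with $\ell(c_1)=0$. The set $\widetilde\SS=\{U_\lambda:U\in\SS',\ \lambda>0\}$ is relatively open in $F^{-1}(0)$. On it we have $c=c_1e^{\nu\theta}$, where $\theta(U)=-2\log|c(U)/c_1|$.

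Rescaling adds $3\log\lambda$ to $U(0)$ and $\log\lambda$ to $\theta$. Therefore the zeros in $\widetilde\SS$ of the homotopy
\[
\big(F(U),\ (1-\tau)U(0)+\tau\theta(U)\big),\qquad\tau\in[0,1],
\]
form a compact set. Thus $\ZZ=\{U\in\widetilde\SS:c(U)=c_1\}$ has degree $1$ for $(F,\theta)$. On $\widetilde\SS$ we have $\ell(c)=\gamma\ell(ic_1)\theta+O(\theta^2)$, and $\ell(ic_1)\ne0$. The linear homotopy from $\theta$ to $\ell(c)/\ell(ic_1)$ therefore creates no new zeros near $\ZZ$, and the proposition follows.
\end{proof}

\section{The linearized system at the singular solution}\label{S5}

With $P=P_2$ we have
\[
r^2\sB_*=\pr_s^2-\pr_s+P^{-2}\nabla_\omega\cdot P^2\nabla_\omega .
\]
The indicial roots are real, and $0$ and $1$ are simple roots, with solutions $1$ and $r$. We fix $\delta\in(0,1/4)$ such that there are no other roots in $[-2\delta,1+2\delta]$. On $\BB\setminus\{0\}$ let
\[
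\YY=H^{k-1}_{-9/4}\times\HH^{k-1}_{-1+\delta},\qquad
\DD=\big\{\Psi\in H^k_{-1/4}\times\HH^k_{1+\delta}:\PP\Psi\in\YY\big\},
\]
the latter with the graph norm. The pair $(e_c,0)$ is not in $\DD$ for $c\neq0$, but $\PP(e_c,0)=(-\pr_T^2e_c,-2\pr_Te_c)$ is in $\YY$.

\begin{proposition}\label{outer}
The operator $\widetilde\PP:\DD\times\R\to\YY$ is either onto, or its range is the kernel of a bounded functional $\Lambda$. In the second case, $\ell(c)=\Lambda\big(\PP(e_c,0)\big)$ does not vanish identically.
\end{proposition}

\begin{proof}
{\it Step 1: the range is closed.} On a small punctured ball, $\PP$ is a small perturbation of $\operatorname{diag}(L_*,\sB_*)$, so it has a right inverse there by (E1). For $0<r<1$ it is elliptic. For $r\ge1/4$ it coincides, in the unknowns $(\phi,T^{-3}w^2\psi)$, with an operator to which Lemma \ref{wave}(i) applies. We patch the three local parametrices with cutoffs whose derivatives are supported in $0<r<1$. The commutators are compact, by interior elliptic regularity. Hence $\PP:\DD\to\YY$ has a right inverse modulo compact operators, and the range of $\widetilde\PP$ is closed.

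{\it Step 2: the cokernel.} We use the pairing $\int(\phi^*f_1+p_*^2\psi^*f_2)\,dx$. A complex functional which annihilates the range is a distribution $\Psi^*=(\phi^*,\psi^*)$ on $\R^3\setminus\{0\}$, supported in $r\le2$, with weights $(-3/4,-\delta)$ at the origin. Extend it to $T>0$ with degrees of homogeneity $(-2,-1)$, and by zero to $T\le0$. The operator $\LL$ is formally symmetric for the corresponding spacetime pairing. Therefore
\[
\LL\Psi^*=0\quad\text{on }\R\times(\R^3\setminus\{0\}),\qquad\Psi^*=0\quad\text{for }T<r/2 .
\]
Since $\Psi^*$ annihilates $(-1,1)$, we also have
\begin{equation}\label{orth}
\int(\phi^*-p_*^2\psi^*)(1,x)\,dx=0 .
\end{equation}
By elliptic regularity, (E2) and \eqref{roots}, at $T=1$ and as $r\to0$,
\begin{equation}\label{expand}
\phi^*=(c_+r^\nu+c_-r^{\bar\nu})\Theta+O(r^{-1/4}),\qquad\psi^*=O(r^{-\delta}).
\end{equation}
Here and in the rest of this proof, such bounds may be differentiated. We claim that
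\begin{equation}\label{claim}
c_-=0\quad\text{implies}\quad\Psi^*=0 .
\end{equation}
Given this, the cokernel has dimension at most one. A nonzero real element has leading term $e_{c^*}$ with $c^*=2c_+\ne0$. Integration by parts and \eqref{wronsk} show that its pairing with $\PP(e_c,0)$ is $-\gamma\Im(c^*\bar c)$; the other boundary terms at the origin vanish by \eqref{expand}. It remains to prove \eqref{claim}, so we assume that $c_-=0$.

{\it Step 3: the Fourier transform in time.} By homogeneity we may write
\[
(\phi^*,\,w^2e^{u_*}\psi^*)=r^{-2}\,\bv(T/r,\omega),\qquad \bv=(v_1,v_2).
\]
The distribution $\bv(\tau,\omega)$ vanishes for $\tau<1/2$. For large $\tau$ it is smooth, with $v_1=c_+\tau^{-2-\nu}\Theta+O(\tau^{-7/4})$ and $v_2=O(\tau^{-1+\delta})$. Let $\widehat\bv(\sigma)=\int e^{-i\sigma\tau}\bv\,d\tau$. In a Sobolev space of negative order on $\Sp$, this is a locally integrable function of $\sigma$, polynomially bounded at infinity. As $\sigma\to0$,
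\begin{equation}\label{smallsigma}
\widehat v_1=A_0(\omega)+c_+\Gamma(-1-\nu)(i\sigma)^{1+\nu}\Theta+O(|\sigma|^{3/4}),\qquad\widehat v_2=O(|\sigma|^{-\delta}).
\end{equation}
The transforms $(\phi_\pm,\psi_\pm)=\int e^{\mp iT}\Psi^*\,dT$ are given by $(\phi_\pm,w^2e^{u_*}\psi_\pm)=r^{-1}\widehat\bv(\pm r,\omega)$. They solve the elliptic system
\begin{equation}\label{helm}
L_*\phi_\pm=-\phi_\pm\mp2ip_*^2\psi_\pm,\qquad\sB_*\psi_\pm=-\psi_\pm\pm2i\phi_\pm .
\end{equation}
Hence they are smooth for $x\ne0$ and polynomially bounded at infinity, with all derivatives. At the origin, $\phi_\pm=O(r^{-1})$ and $\psi_\pm=O(r^{-\delta})$. We apply (E2) to the first equation in \eqref{helm}, and then to the second. By \eqref{roots} and comparison with \eqref{smallsigma}, we find that $A_0=0$ and
\begin{equation}\label{origin}
\phi_\pm=\widehat c_\pm r^\nu\Theta+O(r^{-1/4}),\qquad\psi_\pm=b_\pm+q_\pm r+O(r^{1+\delta}),
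\end{equation}
where $\widehat c_\pm=c_+\Gamma(-1-\nu)(\pm i)^{1+\nu}$ and $b_\pm,q_\pm$ are constants.

{\it Step 4: $q_\pm=0$.} The equations $\LL\Psi^*=0$ imply
\begin{equation}\label{cons}
\nabla\cdot\big(\nabla\phi^*_T+p_*^2\nabla\psi^*\big)=\pr_T^2\big(\phi^*_T-p_*^2\psi^*\big).
\end{equation}
By homogeneity, $\int_{|x|>r}(\phi_T^*-p_*^2\psi^*)\,dx=g(T/r)$ for a distribution $g$ which vanishes for $\tau<1/2$. Also by homogeneity, $\int\phi^*(T,x)\,dx=T\int\phi^*(1,x)\,dx$ for $T>0$. Thus \eqref{orth} and \eqref{expand} give, for large $\tau$,
\[
g(\tau)=-\int_{|x|<1/\tau}(\phi_T^*-p_*^2\psi^*)(1,x)\,dx=O(\tau^{-1+\delta}).
\]
We integrate \eqref{cons} over $\{|x|>r\}$ and take the Fourier transform in $T$. As $r\to0$,
\[
\int_{|x|=r}\big(\pm i\,\pr_r\phi_\pm+p_*^2\,\pr_r\psi_\pm\big)\,dS=r\,\widehat g(\pm r)=O(r^{1-\delta}).
\]
By \eqref{origin} the left-hand side tends to $q_\pm\int_{\Sp}P^2$. Hence $q_\pm=0$.

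{\it Step 5: the sign of the flux.} By \eqref{helm}, the quantities
\[
J_\pm=\Im\int_{|x|=r}\big(\overline{\phi_\pm}\,\pr_r\phi_\pm+p_*^2\,\overline{\psi_\pm}\,\pr_r\psi_\pm\big)\,dS
=\pm\Im\int_{\Sp}\big(\overline{\widehat\bv}\cdot\pr_\sigma\widehat\bv\big)(\pm r,\omega)\,d\omega
\]
do not depend on $r$. Letting $r\to0$ and using Step 4, we get $J_\pm=\gamma|\widehat c_\pm|^2$.

Let $h(\sigma)$ be a real Schwartz function with $h(0)=0$, whose inverse Fourier transform $\check h$ is supported in $[-1/4,1/4]$. Then $h\widehat\bv\in H^1(\R;L^2(\Sp))$, and $\check h*\bv$ is supported in $\tau\ge1/4$. Plancherel's theorem gives
\[
J_+\int_0^\infty h^2-J_-\int_{-\infty}^0h^2
=\Im\iint\overline{h\widehat\bv}\cdot\pr_\sigma(h\widehat\bv)
=-2\pi\iint\tau\,|\check h*\bv|^2\le-\frac\pi2\|\check h*\bv\|_{L^2}^2 .
\]
We take $h(\sigma)=\sigma h_0(\sigma-R)$, with $h_0\ne0$ fixed, and let $R\to\infty$. This yields $J_+\le0$, hence $c_+=0$. Then $J_\pm=0$, and the inequality shows that $h\widehat\bv=0$. Since $h$ is analytic, $\bv=0$. This proves \eqref{claim}.
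\end{proof}

If $\widetilde\PP$ is onto, we set $\Lambda=0$ and $\ell(c)=\Im c$. In both cases $\widetilde\PP$ has a bounded right inverse on $\ker\Lambda$, which we extend to a bounded operator $\widetilde\PP^{-1}$ on $\YY$.

\section{Proof of Theorem \ref{SelfSim}}\label{S6}

We use an inner--outer gluing scheme, in the spirit of \cite{dP}. Let $\ZZ$ be given by Proposition \ref{core}, for the functional $\ell$ just defined.

For $U\in\ZZ$, the operator $\sB_U:\HH^{k+1}_{1+\delta/2}(\R^3)\to\HH^{k-1}_{-1+\delta/2}(\R^3)$ is Fredholm by (E1). An element $h^*$ of its cokernel solves $\nabla\cdot(p^2\nabla h^*)=0$ and is $O(r^{-\delta/2})$. Integration by parts gives $\int p^2|\nabla h^*|^2=0$, so $h^*=0$. Thus $\sB_U$ is onto. It has a right inverse $\sB_U^{-1}$ which is smooth in $U$, and uniformly bounded in $C^1$, on a bounded neighborhood $\mathcal U$ of $\ZZ$.

\subsection{The ansatz}
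Let $\eps=e^{-2\pi j/\gamma}$, with $j$ a large integer, so that $\eps^{-\nu}=\eps^{1/2}$. The unknowns are $U\in\mathcal U$ and
\[
\big(h,\ \Psi=(\phi,\psi),\ \kappa'\big)\in\HH^{k+1}_{1+\delta/2}(\R^3)\times\DD\times\R ,
\]
the latter in a ball of large radius independent of $\eps$. On $\BB$ we set
\begin{gather*}
U^\eps=U(x/\eps)-3\log\eps,\qquad p_\eps=\rho^2e^{U^\eps},\qquad h^\eps=\eps^{1+3\delta/4}h(x/\eps),\qquad\chi_\eps=\chi(r/\eps),\\
\alpha=\chi_\eps\phi,\qquad b=\chi_\eps\psi+h^\eps ,
\end{gather*}
and we look for a solution of \eqref{N} of the form
\[
\tilde u=U^\eps+\eps^{1/2}\alpha,\qquad\tilde y=\eps^{1/2}b,\qquad\kappa=\eps^{1/2}\kappa' .
\]
Let $c=c(U)$ and $\QQ=(\QQ_1,\QQ_2)=\widetilde\PP(\Psi,\kappa')+\PP(e_c,0)$. Then
\begin{equation}\label{split}
N_1=F(U^\eps)+\eps^{1/2}(\chi_\eps\QQ_1+\EE_1),\qquad
N_2=\eps^{1/2}\big(\sB_{U^\eps}h^\eps+\chi_\eps\QQ_2+\EE_2\big).
\end{equation}
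With $R_i=\eps^{-1/2}\pr_T^iU^\eps-\chi_\eps\pr_T^ie_c$, the error terms are
\begin{align*}
\EE_1={}&-R_2+[\square,\chi_\eps]\phi+2(p_\eps^2-p_*^2)\alpha
+\eps^{-1/2}p_\eps^2\big(e^{2\eps^{1/2}\alpha}-1-2\eps^{1/2}\alpha\big)\\
&-(1-\chi_\eps)\kappa'+2\big(\tilde p^2\sD_Tb-\chi_\eps p_*^2\psi_T\big)-\eps^{1/2}\tilde p^2\,\sD b\cdot\sD b,\\[4pt]
\EE_2={}&[\sB_*-\pr_T^2,\chi_\eps]\psi+2\nabla(U^\eps-u_*)\cdot\nabla(\chi_\eps\psi)\\
&-\pr_T^2h^\eps-2R_1-2[\pr_T,\chi_\eps]\phi+(1-\chi_\eps)\kappa'\\
&+2\eps^{1/2}\nabla\alpha\cdot\nabla b-2\tilde u_T\sD_Tb+\kappa(\kappa+1)b .
\end{align*}
They contain at most one derivative of $\Psi$, and at most two derivatives of $U$ and $h$.

\subsection{Estimates of the error terms}
Let $\hat r=r+\eps$. We write $f=O(\varpi)$ if, on each dyadic region $\hat r\sim\lambda$ of $\BB$, the rescaled Sobolev norm of $f$ is at most $C\varpi(\lambda)$. For functions of the type of $y$, including $\EE_2$, the norm is that of $\lambda^{-2}w^2f$. The order is $k+1$ for $U^\eps$ and $h^\eps$, $k$ for $\Psi$, and $k-1$ for the error terms. These spaces are algebras. The operator $\pr_T$ preserves the weight, and $\nabla$ costs a factor $\hat r^{-1}$. Let
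\[
\varpi_1=\max\big(\eps^{1/4}\hat r^{-11/4},\ \hat r^{-9/4}\big),\qquad
\varpi_2=\max\big(\eps^{\delta/4}\hat r^{-1+\delta/2},\ \hat r^{-1+\delta}\big).
\]
In both weights, the first entry is the larger one exactly when $\hat r\le\eps^{1/2}$.

By the definition of $\XX$ and the choice of $\eps$, we have $U^\eps=u_*+\eps^{1/2}e_c+O(\eps^{3/4}\hat r^{-3/4})$ for $r\ge\eps$. For $r\le2\eps$ we have $U^\eps+3\log\eps=O(1)$. Therefore
\begin{gather*}
R_1,R_2=O(\eps^{1/4}\hat r^{-3/4}),\qquad\alpha=O(\hat r^{-1/4}),\qquad b=O(\hat r^2\varpi_2),\\
e^{2\tilde u}=O(\hat r^{-6}),\qquad\tilde u_T=O(\eps^{1/2}\hat r^{-1/2}).
\end{gather*}
Moreover, $U^\eps-u_*$ and $\tilde u-u_*$ are $O(\eps^{1/2}\hat r^{-1/2})$ for $r\ge\eps$. The commutators and $1-\chi_\eps$ are supported where $\hat r\sim\eps$.

We insert these bounds in the formulas above. In $\EE_1$, the term $2\tilde p^2\sD_Th^\eps$ is $O(\eps^{\delta/4}\hat r^{-1})$. All the other terms are $O(\eps^{1/4}\hat r^{-5/2})$, and $\varpi_1\ge\eps^{1/8}\hat r^{-5/2}$. The three lines of $\EE_2$ are, respectively,
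\[
O\big(\eps^{\delta/2}\hat r^{-1+\delta/2}\big),\qquad O\big(\eps^{\delta/4}+\eps^{1/4}\hat r^{-3/4}\big),\qquad O\big(\eps^{1/4}\varpi_2\big).
\]
Since $\delta<1/4$, we conclude that
\begin{equation}\label{errors}
\EE_1=O(\eps^{\delta/4}\varpi_1),\qquad\EE_2=O(\eps^{\delta/4}\varpi_2).
\end{equation}
The error terms are smooth functions of $(U,h,\Psi,\kappa')$. Their first derivatives with respect to these unknowns satisfy \eqref{errors} as well, by the same computation.

\subsection{Solving the system}
Let $\eta=\chi(r/\eps^{1/2})$, so that $\chi_\eps=1$ on the support of $\eta$. By \eqref{split} it suffices to solve
\begin{equation}\label{glue}
F(U)=f_1,\qquad\sB_Uh=f_2,\qquad\widetilde\PP(\Psi,\kappa')=f_3-\PP(e_c,0),
\end{equation}
where
\begin{gather*}
f_1(x)=-\eps^{5/2}\big((1-\eta)\EE_1\big)(\eps x),\qquad f_2(x)=-\eps^{1-3\delta/4}\big((1-\eta)\EE_2\big)(\eps x),\\
f_3=-\eta\,(\EE_1,\EE_2).
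\end{gather*}
There are $O(|\log\eps|)$ dyadic regions. Hence \eqref{errors} gives, for small $\eps$,
\[
\|f_1\|_{H^{k-1}_{-11/4}(\R^3)}+\|f_2\|_{\HH^{k-1}_{-1+\delta/2}(\R^3)}+\|f_3\|_{\YY}\le\eps^{\delta/5},
\]
and the same bound holds for the first derivatives with respect to the unknowns. By the contraction principle, the equations
\[
h=\sB_U^{-1}f_2,\qquad(\Psi,\kappa')=\widetilde\PP^{-1}\big(f_3-\PP(e_c,0)\big)
\]
determine $(h,\Psi,\kappa')$ as a smooth function of $U\in\mathcal U$, bounded in $C^1$ uniformly in $\eps$. The system \eqref{glue} then holds provided that
\[
F(U)=f_1,\qquad\ell(c(U))=\Lambda f_3 .
\]
The right-hand sides tend to zero in $C^1(\mathcal U)$. Since $\ZZ$ has degree $1$, there is a solution $U$ for every large $j$.

\subsection{Smoothness and extension}
By \eqref{ansatz} we have obtained a solution of the flat system in $\{r<2T\}$ which satisfies \eqref{homog}, with $(u,\beta)(1,\cdot)\in H^k(\BB)$ and $\kappa=O(\eps^{1/2})$. On any fixed shell in $\BB\setminus\{0\}$ it is within $O(\eps^{1/2})$ of \eqref{cone} in $H^k$. We apply Lemma \ref{wave}(iii) to $\f=\big(u+(3+\kappa)\log T,\ T^{-3-\kappa}\beta\big)$. The required value of $k$ is independent of $\eps$, and we conclude that the solution is smooth for $r\le3T/2$.

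For $r>T$ we regard $\big(u+(3+\kappa)\log r,\ r^{-3-\kappa}\beta\big)$ as a function of $(\tau,\omega)$, where $\tau=T/r$. It solves a semilinear system, depending smoothly on $\kappa$, with principal part
\begin{equation}\label{dS}
-(1-\tau^2)\pr_\tau^2+\Delta_{\Sp}.
\end{equation}
This system is hyperbolic for $|\tau|<1$, and for $\kappa=0$ it has the smooth solution given by \eqref{cone}. Our Cauchy data at $\tau=3/4$ are smooth, and converge to those of \eqref{cone} in $H^{k-1}\times H^{k-2}$. By Cauchy stability and persistence of regularity, for large $j$ the solution extends smoothly to $0\le\tau\le3/4$ and converges to \eqref{cone} there. This completes the proof of Theorem \ref{SelfSim}. \qed

\section{Proof of Theorem \ref{Main}}\label{S7}

Fix a solution from Theorem \ref{SelfSim} with $|\kappa|\le\min(\varepsilon,1/4)$. We restore the coefficient $\sn(x)$, with $\sn(0)=1$, and no longer require evenness in $z$. Let $R=(T^2+r^2)^{1/2}$ and
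\[
\f=\big(u+(3+\kappa)\log R,\ R^{-3-\kappa}\beta\big).
\]
The system \eqref{sysbeta} takes the form
\begin{equation}\label{feq}
(-\sn^2\pr_T^2+\Delta)\f=R^{-2}\NN\big(\sn,(T,x)/R,\f,R\pr\f\big),
\end{equation}
with $\NN$ smooth. The self-similar solution is a solution $\f_0$, homogeneous of degree $0$, of \eqref{feq} with $\sn\equiv1$. All the steps below preserve axial symmetry.

\subsection{An approximate solution}
Let $\mathcal A^j$ be the space of polynomials in $\log R$ whose coefficients are homogeneous of degree $j$ and smooth on $\{T\ge0\}\setminus\{0\}$. The linearization of the flat equation at $\f_0$ maps $\mathcal A^j$ onto $\mathcal A^{j-2}$. Indeed, Lemma \ref{wave}(ii) gives a solution for $r\le2T$. To extend it to $T=0$ we expand in powers of $\log r$. The coefficients solve a triangular linear system with principal part \eqref{dS}, which is hyperbolic for $0\le\tau\le 3/4$.

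We expand $\sn$ in a Taylor series, and solve \eqref{feq} recursively by a formal series $\f_0+\sum_{j\ge1}\f_j$ with $\f_j\in\mathcal A^j$. Borel summation gives a function which solves \eqref{feq} up to a smooth error vanishing to infinite order at the origin.

Next we remove the Taylor series of this error along $T=0$, by a correction with zero Cauchy data. Its Taylor coefficients in $T$ are determined recursively by the equation. They are smooth in $x$ and vanish to infinite order at $x=0$, since the coefficients of the equation are only polynomially singular. Borel's lemma provides a smooth correction with this Taylor series.

The result is a function $\f_{\rm app}$ such that $\f_{\rm app}-\f_0=O(R^{1/2})$, together with all its derivatives along $R\pr$. It solves \eqref{feq} near the origin up to an error whose derivatives are all $O(T^N)$, for every $N$.

\subsection{An exact local solution}
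We look for $\f=\f_{\rm app}+\g$ on $\{0<T\le T_1,\ r\le2d_0-2T\}$. If $d_0$ is small, the lateral boundary is spacelike. Let $\g$ solve the equation with zero Cauchy data at $T=1/i$, and let
\[
E_j(T)=\sum_{|\alpha|\le j}T^{|\alpha|}\big(\|\nabla^\alpha\pr\g(T)\|_{L^2}+T^{-1}\|\nabla^\alpha\g(T)\|_{L^2}\big).
\]
As long as $E_2\le T^2$, the functions $\g$ and $R\pr\g$ are bounded. Since $R\ge T$, the energy inequality and the Moser estimates then give
\[
E_j'\le C_jT^{-1}E_j+C_{j,N}T^N\qquad\text{for all }j,N ,
\]
with constants independent of $i$. For $N>C_j$, Gronwall's inequality yields $E_j\le C'_{j,N}T^N$. This closes the bootstrap if $T_1$ is small. Letting $i\to\infty$, we obtain a solution $\g$ which vanishes to infinite order at $T=0$.

We thus have a solution $(u^\sharp,y^\sharp)$ of \eqref{sys}, smooth on $\{0\le T\le T_1,\ r\le d_0\}\setminus\{0\}$. It satisfies
\begin{equation}\label{sharp}
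|u^\sharp+(3+\kappa)\log R|+R|\pr u^\sharp|\le C,\qquad|y^\sharp|+R|\pr y^\sharp|\le CR^{1+\kappa},
\end{equation}
and $u^\sharp(T,0)+(3+\kappa)\log T$ has a finite limit as $T\to0$.

\subsection{The initial data}
Let $(u,y)$ correspond to the given solution $\Phi$, and let $y_0$ be the value of $y$ at $t=0$, $x=0$. Adding $y_0$ to $y^\sharp$ preserves the equations. Let $d\le d_0/4$ and $T_0\le d$ be small, and choose $t_*$ so that the slice $t=0$ is $T=T_0$. On this slice we prescribe
\[
(u',y')=\big(1-\chi(r/d)\big)(u^\sharp,y^\sharp+y_0)+\chi(r/d)\,(u,y),
\]
and we interpolate the time derivatives in the same way. These data are smooth and admissible.

For fixed $d$, they are bounded in $C^\infty(\{d/4\le r\le4d\})$ uniformly in $T_0$. The solution therefore exists on $\{d/2\le r\le3d\}$ for a time independent of $T_0$. If $T_0$ is small enough, it exists up to $T=0$. By finite speed of propagation, it equals $(u^\sharp,y^\sharp+y_0)$ near $r=d/2$ and $(u,y)$ near $r=3d$. Patching the three solutions gives $\Phi'$, with $\mathcal O=\{r<3d\}$. On the axis $X'/\rho^2=e^{u'}$, and $A/\rho^2$ is smooth and positive. This proves (b).

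Let $\tilde\e=\sn^2(u_t^2+p^2y_t^2)+|\nabla u|^2+p^2|\nabla y|^2$, with the original time $t$ and coefficient $\sn$. Since \eqref{inv} is an isometry,
\[
\e-\tilde\e=\frac4\rho\,\pr_\rho\log(1+p^2y^2).
\]
The logarithm vanishes on the axis, so the integral of this difference over $\mathcal O$ is the same for $\Phi$ and $\Phi'$. By \eqref{sharp}, at $t=0$ we have $\tilde\e[\Phi']\le CR^{-2}$ for $r\le d$. For $d\le r\le3d$ we have
\[
|\pr u'|\le Cd^{-1}|\log d|,\qquad p'\le Cd^{-1-\kappa},\qquad|\pr y'|\le C(1+d^\kappa).
\]
Therefore
\[
\int_{\mathcal O}\big(\e[\Phi']+\e[\Phi]\big)\,dx\le C\big(d\log^2d+d^{1-2|\kappa|}\big).
\]
Choosing first $d$ and then $T_0$ small proves (a). \qed

\appendix
\section{Linear and topological tools}

\subsection{Conical elliptic operators}
Let $L$ be $L_m$ or $\sB_*$, acting on axially symmetric even functions. For $\sB_*$, read $\HH$ in place of $H$. For $L_m$ with $m<2$, take $j=0$. An indicial root is a number $\lambda$ such that $L(r^\lambda f(\omega))=0$ for some $f\ne0$. Assume that $\sigma,\sigma'$ are not real parts of indicial roots. The following facts are standard \cite{LM}; for these operators they follow by separation of variables.

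\smallskip
\noindent(E1) $L:H^{j+2}_\sigma\to H^j_{\sigma-2}$ is an isomorphism on $\R^3\setminus\{0\}$. The inverses for two weights agree if no root has real part between them. An elliptic operator on $\R^3$ which is asymptotic to $L$ at infinity, in the scale-invariant sense, is Fredholm between the corresponding spaces. As $\sigma$ increases, its index increases by the number of roots crossed.

\smallskip
\noindent(E2) Suppose that $f\in H^0_\sigma$ and $Lf\in H^j_{\sigma'-2}$ near $0$, or near infinity. Then near that end $f$ is the sum of an element of $H^{j+2}_{\sigma'}$ and of finitely many homogeneous solutions, whose roots have real parts between $\sigma$ and $\sigma'$.

\subsection{The degree modulo two}
Let $G$ be a smooth Fredholm map of index zero between open subsets of separable Hilbert spaces. Let $\ZZ$ be a compact, relatively open subset of $G^{-1}(0)$. The degree of $\ZZ$ is the parity of the number of solutions of $G=f$ near $\ZZ$, where $f$ is a small regular value \cite{Sm}. It is additive. It is invariant under smooth Fredholm homotopies along which the selected zeros form a compact, relatively open set. If it equals $1$, then every smooth map sufficiently close to $G$ in $C^1$, on a given neighborhood of $\ZZ$, has a zero in that neighborhood.

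\subsection{Homogeneous wave equations}
Here $\square=-\pr_T^2+\Delta$. Consider a system
\[
\mathcal W=\square+T^{-1}V^\mu(x/T)\pr_\mu+T^{-2}Q(x/T),
\]
with $V,Q$ smooth on $\overline\BB$. Let $\mathcal W(\lambda)f=T^{2-\lambda}\mathcal W\big(T^\lambda f(x/T)\big)$. Its domain $\{f\in H^k(\BB):\mathcal W(\lambda)f\in H^{k-1}(\BB)\}$ does not depend on $\lambda$. Part (i) of the next lemma is an elementary case of Vasy's theory \cite{Va}.

\begin{lemma}\label{wave}
(i) There is a constant $C_0$, depending only on $\sup|V|$, such that $\mathcal W(\lambda)$ is Fredholm of index zero into $H^{k-1}(\BB)$ for $\Re\lambda<k-C_0$. Its inverse is meromorphic in this half-plane.

(ii) Let $g\in C^\infty(\overline\BB)$ and $j,l\in\mathbb N$. The equation $\mathcal W\f=T^{j-2}(\log T)^lg(x/T)$ is solved by a finite sum $\sum_iT^j(\log T)^if_i(x/T)$, with $f_i\in C^\infty(\overline\BB)$.

(iii) Let $\f$ be homogeneous of degree $0$, with $\f(1,\cdot)\in H^k(\BB)$. Suppose that $\square\f=T^{-2}\NN(x/T,\f,T\pr\f)$, with $\NN$ smooth. Let $K$ be a bound, for $T=1$ and $r\ge1/4$, on the derivative of $\NN$ in its last argument along $\f$. If $k\ge k_0(K)$, then $\f(1,\cdot)$ is smooth for $r\le3/2$.
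\end{lemma}

\begin{proof}
(i) Let $E(T)=\|\nabla^{k-1}\pr\f(T)\|_{L^2(r<2T)}$. The boundary $r=2T$ is spacelike, so the energy inequality gives
\[
E(1/2)\le C_1E(1)+C\sup_{1/2\le T\le1}\big(\|\mathcal W\f\|_{H^{k-1}}+\|\f\|_{H^{k-1}}+\|\pr_T\f\|_{H^{k-2}}\big),
\]
where $C_1$ depends only on $\sup|V|$. For $\f=T^\lambda f(x/T)$ we have $E(1/2)=2^{k-\Re\lambda-3/2}E(1)$. If $k-\Re\lambda$ is large, it follows that
\[
\|f\|_{H^k}\le C\|\mathcal W(\lambda)f\|_{H^{k-1}}+C\|f\|_{H^{k-1}},
\]
so $\mathcal W(\lambda)$ is semi-Fredholm. In scale-invariant norms, the propagator from $T'$ to $T<T'$ is bounded by a power of $T'/T$. For $\Re\lambda$ very negative, Duhamel's formula from $T'=\infty$ therefore shows that $\mathcal W(\lambda)$ is invertible. Continuity of the index and the analytic Fredholm theorem give (i).

(ii) Take $l!\operatorname{Res}_{\lambda=j}\big[(\lambda-j)^{-l-1}T^\lambda\,\mathcal W(\lambda)^{-1}g\big]$. The inverses for different $k$ agree by analytic continuation, so the coefficients are smooth.

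(iii) For $r<1$ the equation at $T=1$ is elliptic, and $\f$ is smooth there. Suppose that $\f(1,\cdot)\in H^j(\{r<R_1\})$ with $j\ge k$, and let $3/2<R_2<R_1$. For $|\alpha|=j-1$ set $\g=\chi(4r/T)\nabla^\alpha\f$. By the Moser estimates, $\square\g+T^{-1}V^\mu\pr_\mu\g$ is bounded in $H^1$ for $1/2\le T\le1$, where $V$ is Lipschitz and $|V|\le CK$. For small $h\in\R^3$ let
\[
E(T,h)=\|\pr\g(T,\cdot+h)-\pr\g(T,\cdot)\|_{L^2(r<R_2T)} .
\]
The energy inequality gives $E(1/2,h)\le C_KE(1,h)+C|h|$, and homogeneity gives $E(1/2,h)=2^{j-3/2}E(1,2h)$. If $k$ is large in terms of $K$, we obtain
\[
E(1,2h)\le\tfrac12E(1,h)+C|h| .
\]
Since $E(1,\cdot)$ is bounded, iteration yields $E(1,h)\le C|h|$. Hence $\f(1,\cdot)\in H^{j+1}(\{r<R_2\})$, and we conclude by induction on $j$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} R. Antonelli and E. Hatefi, \emph{On self-similar axion-dilaton configurations}, arXiv:1912.00078.
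\bibitem{Bi} P. Bizo\'n, \emph{Equivariant self-similar wave maps from Minkowski spacetime into 3-sphere}, Comm. Math. Phys. 215 (2000).
\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem{CST} T. Cazenave, J. Shatah and A. S. Tahvildar-Zadeh, \emph{Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 68 (1998).
\bibitem{CRS} C. Collot, P. Rapha\"el and J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. 260 (2019).
\bibitem{CR} M. Crandall and P. Rabinowitz, \emph{Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Rational Mech. Anal. 58 (1975).
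\bibitem{dP} M. del Pino, C.-C. Lai, M. Musso, J. Wei and Y. Zhou, \emph{New type II finite time blow-up for the energy supercritical heat equation}, arXiv:2006.00716.
\bibitem{DG} R. Donninger and I. Glogi\'c, \emph{On the existence and stability of blowup for wave maps into a negatively curved target}, Anal. PDE 12 (2019).
\bibitem{EHH} D. Eardley, E. Hirschmann and J. Horne, \emph{Continuous self-similarity and $S$-duality}, arXiv:gr-qc/9511024.
\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979).
\bibitem{Hi} P. Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253.
\bibitem{IK} A. D. Ionescu and S. Klainerman, \emph{On the global stability of the wave-map equation in Kerr spaces with small angular momentum}, Ann. PDE 1 (2015); arXiv:1412.5679.
\bibitem{JL} D. Joseph and T. Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal. 49 (1973).
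\bibitem{KS} J. Krieger and W. Schlag, \emph{Concentration compactness for critical wave maps}, EMS Monographs in Mathematics, 2012.
\bibitem{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{Lo} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES lecture notes, 1965.
\bibitem{SZ} R. Schoen and X. Zhou, \emph{Convexity of reduced energy and mass angular momentum inequalities}, Ann. Henri Poincar\'e 14 (2013).
\bibitem{Sh} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).
\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010).
\bibitem{St} J. Stogin, \emph{Global stability of the nontrivial solutions to the wave map problem from Kerr $|a|\ll M$ to the hyperbolic plane under axisymmetric perturbations preserving angular momentum}, arXiv:1610.03910.
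\bibitem{Sz} J. Szeftel, \emph{Kerr stability in the full subextremal range}, arXiv:2609.40068.
\bibitem{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).
\bibitem{Wei} X. Wei, \emph{Finite-time blowup for six-dimensional wave maps into a negatively curved target}, arXiv:2611.35933.
\bibitem{We} G. Weinstein, \emph{On rotating black holes in equilibrium in general relativity}, Comm. Pure Appl. Math. 43 (1990).
\end{thebibliography}

\end{document}
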